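\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\hess}{\nabla^2}
\newcommand{\gra}{\nabla}
\newcommand{\de}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Optimal Local Estimates for Some Fully Nonlinear Elliptic Equations with Rough Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the regularity of the data that is needed for local Hessian estimates of
equations of Schouten tensor type. For $\gs_k$, Dini continuity of the right-hand
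side is sufficient, and no weaker modulus is. For the quotients $\gs_k/\gs_l$, a
H\"older exponent is sufficient exactly when it exceeds $2/3$. We also find the
critical exponent for the lower order tensor, and we prove local gradient
estimates with a bounded right-hand side. The equation is never differentiated.
\end{abstract}
\vskip 1em

Throughout, $(M,g)$ is a smooth Riemannian manifold of dimension $n\ge2$. We ask how
rough the data of a fully nonlinear elliptic equation on $M$ may be before the
local estimates for its solutions break down. The guiding example comes from
conformal geometry:
\begin{equation}\label{e:sk}
\gs_k^{\frac1k}\Big(g^{-1}\big(\hess u+du\otimes du-\tfrac12|\gra u|^2g+A_g\big)\Big)=f(x)\,e^{-2u}.
\end{equation}

Local $C^2$ estimates for (\ref{e:sk}) go back to Chang, Gursky and Yang \cite{CGY}
and to P.~Guan and G.~Wang \cite{GW}. S.-Y.~S. Chen \cite[Theorem 1]{Ch} extended them
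to general concave symmetric operators applied to
\begin{equation}\label{e:model}
W=\hess u+a(x)\,du\otimes du+b(x)|\gra u|^2g+B(x),
\end{equation}
where $b<0$ and $a+nb<0$. The sign of $b$ is essential \cite{STW}. It is an instance
of the condition of Ma, Trudinger and Wang \cite{MTW}, under which Jiang and Trudinger
\cite[Theorem 1.1]{JT} proved interior Hessian estimates for general augmented Hessian
equations in $\mathbb R^n$. These theorems require two derivatives of the data. The
local gradient estimates of Y.Y.~Li \cite{Li} and of Chu, Li and Li \cite{CLL}, which
do not need concavity, require one.

Rougher right-hand sides have been treated in two settings. For the determinant,
Liu, Trudinger and Wang \cite{LTW} proved Dini and Schauder estimates in optimal
transportation. For $\gs_k(D^2u)=f$, with no lower order tensor, there has been much
recent progress. When $k=2$, interior estimates were obtained by Chen, Zhou and Zhu
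\cite{CZZ} for H\"older $f$, and by Hung, Liu and Trudinger \cite{HLT} for Dini $f$.
When $k\ge3$ there are singular solutions, and the Schauder estimates of Jin, Liu and
Zhang \cite{JLZ} are conditional on extra regularity of $u$. We know of no estimate
of this kind for (\ref{e:sk}) with $1<k<n$, or for its quotient version.

We treat all of these operators, on any manifold, and the conditions we obtain are
sharp. The general equation is
\begin{equation}\label{e:main}
F(g^{-1}W)=\psi(x,u,\gra u),\qquad W=\hess u+A(x,u,\gra u).
\end{equation}
The operator is as in \cite{Ch}. The cone $\Gamma$ is open, convex and symmetric, with
$\Gamma_n^+\subset\Gamma\subset\Gamma_1^+$, where
$\Gamma_k^+=\{\gs_1,\dots,\gs_k>0\}$. The function $F\in C^1(\Gamma)$ is symmetric and
homogeneous of degree one, $F(\one)=1$ for $\one=(1,\dots,1)$, and

\smallskip
(S0) $F>0$;\qquad (S1) $F$ is concave;\qquad (S2) $F_i=\de F/\de\gl_i>0$.
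\smallskip

\noindent These conditions are always in force. A function $u$ is \emph{admissible} if
the eigenvalues of $g^{-1}W$ lie in $\Gamma$. Put $\cT=\sum_iF_i$. We also use the
following conditions, each required on all of $\Gamma$ and for all $i$, with some
$\gamma_0,\mu_0,\mu_1>0$:

\smallskip
(E$_\gamma$)\quad $F_i\ge\gamma_0\,(F/|\gl|)^{1+\gamma}$;\par
(E$'_\tau$)\quad $F_i\ge\gamma_0\,(F/|\gl|)^{1+\tau}\,\cT$;\par
(A)\quad\ \ $\cT\ge\mu_0\,(|\gl|/F)^{\mu_1}$.
\smallskip

\noindent Let $F_{k,l}$ be $(\gs_k/\gs_l)^{1/(k-l)}$ on $\Gamma_k^+$, normalized, where
$0\le l<k\le n$. We shall see that $F_{k,0}$ satisfies (E$_0$), that $F_{k,l}$
satisfies (E$_1$) for $l\ge1$, and that both satisfy (E$'_\tau$) with
$\tau=\max(k-l-1,1)$. The mean $H_\gamma=(\frac1n\sum\gl_i^{-\gamma})^{-1/\gamma}$ on
$\Gamma_n^+$ satisfies (E$_\gamma$).

On the tensor $A$ we impose the strict Ma--Trudinger--Wang condition, in this form:

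\smallskip
(R) There are $\delta,K>0$ such that
$p\mapsto A(x,z,p)(\xi,\xi)+\delta|p|^2-K\langle p,\xi\rangle^2$ is concave for
every $(x,z)$ and every unit vector $\xi$.
\smallskip

\noindent For (\ref{e:model}) it holds as soon as $b\le-\delta$ and $a\le K$.

Next we fix notation. $B_r$ is a relatively compact geodesic ball with $r\le1$.
Dependence on $g$ means dependence on bounds for $Rm$ and $\gra Rm$, and on a lower
bound for the injectivity radius, over $B_r$. Along a geodesic we use a parallel
orthonormal frame, so that $A$ and $\psi$ become functions of
$(s,z,p)\in\mathbb R\times\mathbb R\times\mathbb R^n$. Norms and moduli refer to these
functions, uniformly over geodesics; bounds in local coordinates imply such bounds.
For $0<\alpha\le1$, the class $\cC^\alpha$ consists of the bounded functions that are
$\alpha$-H\"older in $(x,z)$ and Lipschitz in $p$. For $1<\alpha\le2$, it consists of
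the bounded functions with first derivatives in $\cC^{\alpha-1}$. Thus
$\cC^2=C^{1,1}$. A \emph{modulus} is a continuous, concave, nondecreasing function
$\omega$ on $[0,\infty)$ that vanishes only at $0$. It is \emph{Dini} if
$\int_0^1\omega(t)\,dt/t<\infty$.

\begin{theorem}\label{t:hess}(Hessian estimates)
Let $u\in C^2(B_r)$ be an admissible solution of (\ref{e:main}) with $|\gra u|\le L$.
On the set $\{x\in B_r,\ |z-u(x)|\le1,\ |p|\le L+1\}$, assume that $A\in\cC^2$
satisfies (R), that $0<\psi\le\Lambda$, and that one of the following holds.

\underline{case (a)}: $F$ satisfies (E$_0$), and $\log\psi$ has a Dini modulus
$\omega$ in $(x,z,p)$.

\underline{case (b)}: $F$ satisfies (E$_\gamma$) with $\gamma>0$, $\psi\ge1/\Lambda$
is convex in $p$, and $\psi\in\cC^\alpha$ for some $\alpha>\frac{2\gamma}{2+\gamma}$.

\underline{case (c)}: $\psi\in\cC^2$, and either $\psi$ is convex in $p$ or $F$
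satisfies (A).

\noindent Then
$$\sup_{B_{r/2}}|\hess u|\le C,$$
where $C$ depends only on $n,r,g$ and the constants, norms and modulus in the
hypotheses. If $F$ also satisfies (E$'_\tau$) with $\tau>0$, and $\psi\ge1/\Lambda$,
then in each case it is enough that $A\in\cC^{\alpha'}$ for some
$\alpha'>\frac{2\tau}{2+\tau}$.
\end{theorem}

For the tensor (\ref{e:model}) the gradient bound can be removed. Let
$\gl^*(x)=(a+b,b,\dots,b)$.

\begin{theorem}\label{t:grad}(Gradient estimates)
Let $W$ be given by (\ref{e:model}), where $|a|,|b|,|B|\le\Lambda$, $b\le-\delta_1<0$,
and $a,b$ have a modulus $\omega$. Let $u\in C^2(B_r)$ be admissible, and assume one of
the following.

\underline{case (a)}: $F(g^{-1}W)\le\Lambda$, and
$\dist(\gl^*,\de\Gamma)\ge\delta_2>0$.

\underline{case (b)}: $F(g^{-1}W)=(1+|\gra u|^2)\,h(x,\gra u)$, and
$\dist(\gl^*,\Gamma)\ge\delta_2>0$. Here $h\le\Lambda$ and
$|h(x,p)-h(y,q)|\le\omega\big(\dist(x,y)+\frac{|p-q|}{1+|p|}\big)$.

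\noindent Then $\sup_{B_{r/2}}|\gra u|\le C(n,r,g,\Lambda,\delta_1,\delta_2,\omega)$.
\end{theorem}

The condition on $\gl^*$ follows from Chen's condition $a+nb\le-\delta<0$. If
$\Gamma\subset\Gamma_2^+$ it holds for \emph{every} $a$, since then
$\gl_2+\dots+\gl_n>0$ on $\Gamma$. For $a=1$, $b=-\frac12$, the condition in case (a)
is that of \cite{CLL}. It cannot be dropped when $F$ vanishes on $\de\Gamma$: if
$\gl^*\in\de\Gamma$, then $u=Lx_1$ solves $F(W)=1$ in $\mathbb R^n$ with $B=\eps g$ for
a suitable $\eps\in(0,1]$, however large $L$ is.

Case (c) of Theorem~\ref{t:hess} with $A\in\cC^2$ is essentially known \cite{Ch,JT}.
We include it because, together with Theorem~\ref{t:grad}, it gives back the three
cases of Chen's theorem.

We say that the Hessian estimate \emph{fails} for a class of data if there are smooth
admissible solutions on a fixed ball, bounded in $C^1$, with data bounded in that
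class and $\psi$ between two positive constants, whose Hessians at the center are
unbounded.

\begin{theorem}\label{t:sharp}(Optimality)
Let $W$ be given by (\ref{e:model}) with $a=1$, $b=-\frac12$, and let $k\ge2$.

\underline{case (a)}: Let $F=F_{k,0}$ and $B=0$. If $\omega$ is not Dini, the estimate
fails for $\psi=f(x)$ with modulus a fixed multiple of $\omega$.

\underline{case (b)}: Let $F=F_{k,l}$ with $l\ge1$ and $\gamma=1$, or let $F=H_\gamma$.
With a fixed smooth $B$, the estimate fails for $\psi=f(x)$ in
$\cC^{2\gamma/(2+\gamma)}$. It also fails for smooth $\psi=h(|p|^2)$, so convexity in
$p$ cannot be omitted.

\underline{case (c)}: Let $F=F_{k,l}$ and $\tau=\max(k-l-1,1)$. The estimate fails for
constant $\psi$ and $B$ in $\cC^{2\tau/(2+\tau)}$.
\end{theorem}

This settles the question for all the operators $F_{k,l}$ with $k\ge2$. For $\gs_k$, the
estimate holds exactly for Dini moduli of $f$, and exactly for H\"older exponents of
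$B$ above $2(k-1)/(k+1)$. For quotients, it holds exactly for exponents of $f$ above
$2/3$, and for exponents of $B$ above $2\tau/(2+\tau)$. Letting $\gamma\to\infty$ shows
that no exponent below $2$ works for all $F$ satisfying (S0)--(S2). All our results
are a priori estimates; we do not discuss the regularity of weak solutions.

The proof of Theorem~\ref{t:hess} applies the maximum principle to the second divided
difference of $u$ at three points of a geodesic. A three-point function with a moving
middle point and a Dini profile was used in \cite{HLT} for $\gs_2(D^2u)$ and
$\det D^2u$. We move the three points independently, by means of the generator of
Dyson's Brownian motion \cite{Dy,KM}. This yields one good term, which involves only
the smallest eigenvalue of the linearized operator. Condition (R) yields a second one,
and the critical exponents come from balancing the two. Theorem~\ref{t:grad} uses the
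two-point method of Ishii and Lions \cite{IL}. At small scales we combine a reflection
with a negative direction of the Hessian, as Liu, Ma and Zang \cite{LMZ} do for
$\Gamma_k^+$, following Trudinger \cite{Tr}.

Section~\ref{s:back} collects the algebraic facts, and Section~\ref{s:app} gives
applications. The three theorems are proved in Sections~\ref{s:hess}, \ref{s:grad} and
\ref{s:sharp}.

\section{Background}\label{s:back}

We also write $\Gamma$ for the set of symmetric matrices with eigenvalues in $\Gamma$.
It is a convex cone, $F$ is concave on it, and the eigenvalues of
$F^{ij}=\de F/\de W_{ij}$ are the $F_i$ \cite{CNS}. Concavity and homogeneity give
$\cT\ge1$, $F\le\gs_1/n$, and
\begin{equation}\label{e:mono}
X\in\Gamma,\ t\ge0,\ Y\ge X+tI\quad\Longrightarrow\quad Y\in\Gamma,\ \ F(Y)\ge F(X)+t.
\end{equation}
If only $X\in\overline\Gamma$, and $t>0$, we still get $F(Y)\ge t$.

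\begin{lemma}\label{l:ops}
(a) Let $\mathcal P$ be a symmetric polynomial of degree $k$, hyperbolic in the sense of
G\aa rding, whose cone satisfies $\Gamma_n^+\subset\Gamma\subset\Gamma_1^+$. Then
$\de_i\log\mathcal P\ge1/\gs_1$ on $\Gamma$. In particular $\mathcal P^{1/k}$ satisfies
(E$_0$).

(b) $F_{k,l}$ satisfies (E$_1$), and (E$'_\tau$) with $\tau=\max(k-l-1,1)$.
\end{lemma}

\begin{proof}
(a) For $\gl,v\in\Gamma$ we have
$\mathcal P(\gl-tv)=\mathcal P(\gl)\prod_j(1-t/t_j)$ with all $t_j>0$ \cite{Ga}. The point
$\gl-tv$ stays in $\Gamma\subset\Gamma_1^+$ for $0\le t<\min t_j$. Hence
$\de_v\log\mathcal P=\sum1/t_j\ge\gs_1(v)/\gs_1(\gl)$. Let $v$ tend to the $i$th
coordinate vector $e_i$.

(b) Let $q_j=\gs_j/\gs_{j-1}$ for $1\le j\le k$, and let $\gs_{j;i}$ be $\gs_j$ with
$\gl_i$ omitted. By Newton's inequality and (a),
$$\de_iq_j=\frac{\gs_{j-1;i}^2-\gs_{j;i}\,\gs_{j-2;i}}{\gs_{j-1}^2}
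\ge\frac1j\Big(\frac{\gs_{j-1;i}}{\gs_{j-1}}\Big)^2\ge\frac{q_j^2}{j\,\gs_1^2}.$$
Now $F^{k-l}$ is a constant multiple of $q_{l+1}\cdots q_k$. Therefore
$$\de_i\log F\ge c\,q_{l+1}/\gs_1^2,\qquad
\sum_j\de_j\log F\le\sum_j\de_j\log\gs_k\le C/q_k.$$
The Newton--Maclaurin inequalities give $q_j\le Cq_{j-1}$. So $q_{l+1}\ge cF$, which
proves (E$_1$), and every $q_j$ is at most $C\gs_1$. Finally
$F_i/\cT\ge c\,q_{l+1}q_k/\gs_1^2$. This is at least $c(F/\gs_1)^2$ if $k-l=1$, and at
least $c(F/\gs_1)^{k-l}$ if $k-l\ge2$.
\end{proof}

The next lemma is the reason why case (a) of Theorem~\ref{t:hess} needs neither (A) nor
convexity.

\begin{lemma}\label{l:grow}
Assume (E$_0$). If $\gl\in\Gamma$ and $|\gl|\le R\,F(\gl)$, then for each $i$
$$2\cT(\gl)+R\,F_i(\gl)\ge\big(R/(1+\sqrt n)\big)^{\gamma_0}.$$
\end{lemma}

\begin{proof}
Normalize $F(\gl)=1$, and note that $R\ge1$. Let $\mu(s)=\gl+R\one+sRe_i$. Then
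$F(\mu(0))\ge R$, and (E$_0$) gives
$\frac d{ds}\log F(\mu(s))\ge\gamma_0/(1+\sqrt n+s)$. Hence
$F(\mu(R))\ge R\,(R/(1+\sqrt n))^{\gamma_0}$. By concavity,
$F(\mu(R))\le1+R\cT(\gl)+R^2F_i(\gl)$.
\end{proof}

\begin{lemma}\label{l:neg}
Let $X\in\overline\Gamma$ satisfy $X\le RI$ and $X(e,e)\le-T<0$ for a unit vector $e$.
Then $X+T\,e\otimes e-c(n)\,T^3R^{-2}I\in\overline\Gamma$.
\end{lemma}

\begin{proof}
Scale so that $R=1$. As $\operatorname{tr}X\ge0$, we have $T\le\|X\|\le n$. Choose an
orthonormal basis with $e_1=e$ in which $X$ is diagonal on $e^\perp$. Averaging over
sign changes shows that the diagonal part of $X$ lies in $\overline\Gamma$. Average it
further over the transpositions $(1\,j)$, $2\le j\le n$. The result is a diagonal
matrix $\bar X\in\overline\Gamma$ with
$$\bar X_{jj}=\vartheta X_{jj}+\frac{X_{11}}{n-1}\quad(j\ge2),\qquad
\vartheta=\frac{n-2}{n-1}.$$
So $E=\bar X-\vartheta X$ has $\|E\|\le2n$, and $E\le-\frac T{n-1}I$ on $e^\perp$. By the
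Cauchy inequality, $E\le\frac CT\,e\otimes e-\frac T{2n}I$ for some $C=C(n)\ge n^2$. Take
$\eta=T^2/C\le1$. Then $X+\eta E=(1-\eta\vartheta)X+\eta\bar X$ lies in
$\overline\Gamma$, and $X+\eta E\le X+T\,e\otimes e-\frac{T^3}{2nC}I$.
\end{proof}

We turn to divided differences. For $s_1<s_2<s_3$ put
$$\rho_1=s_2-s_1,\quad\rho_3=s_3-s_2,\quad\rho=\rho_1+\rho_3,\quad
\rho'=\min(\rho_1,\rho_3),\quad\bar s=\tfrac13(s_1+s_2+s_3).$$
Note that $\frac12\rho'\rho\le\rho_1\rho_3\le\rho'\rho$. For a function $U(s)$ with values
$U_i=U(s_i)$, let
$$[U]=\sum_{i=1}^3c_iU_i=\sum_{i=1,3}c_i(U_i-U_2),\qquad
c_1=\frac1{\rho_1\rho},\quad c_2=-\frac1{\rho_1\rho_3},\quad c_3=\frac1{\rho_3\rho}.$$
Then $[1]=[s]=0$ and $\sum_{i=1,3}c_i\rho_i^2=1$. For $U\in C^2$, $[U]$ is an average
of $U''/2$. It extends to a symmetric function of $(s_1,s_2,s_3)$, which is $C^1$ where
the three points do not all coincide. With the Vandermonde determinant
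$V=\rho_1\rho_3\rho$, define
$$\cD=\Delta_s+2\,\gra_s\log V\cdot\gra_s .$$

\begin{lemma}\label{l:dyson}
For $C^2$ functions $U,\chi,\varphi$ of one variable,
$$\cD[U]=[U''],\qquad \cD\chi(\bar s)=\tfrac13\chi''(\bar s),\qquad
\cD\varphi(\rho)=\frac{2(\rho^2\varphi')'}{\rho^2}+\frac{2\rho\,\varphi'}{\rho_1\rho_3}.$$
\end{lemma}

\begin{proof}
In $V[U]=(s_3-s_2)U_1-(s_3-s_1)U_2+(s_2-s_1)U_3$, the coefficient of $U_i$ is linear
and independent of $s_i$. So $\Delta_s(V[U])=V[U'']$. Taking $U=s^2$ gives
$\Delta_sV=0$, and the first identity follows. The other two follow from
$\sum_i\de_i\log V=0$ and $(\de_3-\de_1)\log V=2/\rho+1/\rho_1+1/\rho_3$.
\end{proof}

A \emph{weight} is a positive $C^1$ function $\beta$ on $(0,\infty)$ such that
$t\beta(t)$ is nondecreasing and $\|\beta\|=\int_0^\infty\beta(t)\,dt/t$ is finite. A sum
of weights is a weight. Also $\beta\le\|\beta\|$, because
$\beta(t)\ge t_0\beta(t_0)/t$ for $t\ge t_0$. Given $\alpha$, we write
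$\kappa=\min(\alpha,1)$.

\begin{lemma}\label{l:weight}
Let $\gamma,N,\eps>0$ and $\frac{2\gamma}{2+\gamma}<\alpha<2$. For every sufficiently
large $m$ there is a weight $\beta$ with $\|\beta\|\le\eps$ such that
$$N\rho^{\alpha-\kappa}\rho'^{\,\kappa}<m^{-\gamma}\beta(\rho)+m^2\rho'\rho
\qquad\text{whenever }0<\rho'\le\rho.$$
\end{lemma}

\begin{proof}
The hypothesis on $\alpha$ lets us choose $\nu$ with
$\gamma/\alpha<\nu<2/(2-\alpha)$. Put $t=m^\nu\rho$, $t'=m^\nu\rho'$ and
$\beta=\eps'\,(t/(1+t^2))^\kappa$. This is a weight, and $\|\beta\|\le\eps$ for a small
$\eps'$ independent of $m$. The desired inequality reads
$$Nt^{\alpha-\kappa}t'^{\,\kappa}<m^{\nu\alpha-\gamma}\beta+m^{2-\nu(2-\alpha)}\,t't.$$
Both powers of $m$ are positive, so it is enough to show that
$t^{\alpha-\kappa}t'^{\,\kappa}\le2\beta/\eps'+t't$. If $t\le1$, the left side is at most
$t^\kappa\le2\beta/\eps'$. If $t\ge1$ and $\alpha>1$, it is at most $t't$. If $t\ge1$ and
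$\alpha\le1$, it equals $t'^{\,\kappa}$. This is at most $t^{-\kappa}\le2\beta/\eps'$
when $t't\le1$, and at most $t't$ otherwise.
\end{proof}

Finally, for a modulus $\omega$ the ratio $\omega(t)/t$ is nonincreasing. Averaging
$\omega(st)$ over $s\in(1,2)$ with a smooth compactly supported density gives a modulus
between $\omega$ and $2\omega$. So we may assume that $\omega$ is smooth on
$(0,\infty)$, with $|t^j\omega^{(j)}|\le C_j\omega$.

\section{Applications}\label{s:app}

1. \emph{The Schouten tensor}
\vskip .5em

Let $n\ge3$ and $g_u=e^{-2u}g$. The tensor in (\ref{e:sk}) is the Schouten tensor
$A_{g_u}$. In this application the constants also depend on a bound for $\gra^2Rm$.
The first estimate below was known for $f\in C^2$ \cite{GV,Ch}.

\begin{corollary}\label{c:conf}
Let $u\in C^2(B_r)$ be an admissible solution of
$F_{k,l}(g^{-1}A_{g_u})=f(x)e^{-2u}$.

(i) If $l=0$ and $\log f$ has a Dini modulus $\omega$, then
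$$\sup_{B_{r/2}}\big(|\gra u|^2+|\hess u|\big)\le
C(n,g,\omega)\Big(r^{-2}+\sup_{B_r}fe^{-2u}\Big).$$

(ii) Let $\log f\in C^\alpha$, where $0<\alpha<1$ if $l=0$, and $\frac23<\alpha<1$ if
$l\ge1$. Then
$$\|u\|_{C^{2,\alpha}(B_{r/2})}\le
C\big(n,r,g,\alpha,\|\log f\|_{C^\alpha},\sup|u|\big).$$
\end{corollary}

\begin{proof}
Here $\gl^*=\frac12(1,-1,\dots,-1)$ has negative trace, so Theorem~\ref{t:grad}(a)
applies.

(i) Let $\varrho^{-2}=4(r^{-2}+\sup fe^{-2u})$ and $x\in B_{r/2}$. In the metric
$\varrho^{-2}g$ the ball $B_\varrho(x)$ has radius one, and the tensor $A_{g_u}$ is
unchanged. The right-hand side becomes $\varrho^2fe^{-2u}\le1$, while the geometric
bounds and the modulus of $\log f$ only improve. Theorem~\ref{t:grad}(a) followed by
Theorem~\ref{t:hess}(a) bounds the gradient and the Hessian at $x$. Now scale back.

(ii) Theorems~\ref{t:grad} and \ref{t:hess} bound $u$ in $C^2$ on smaller balls. So
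$A_{g_u}$ stays in a compact subset of $\Gamma_k^+$, on which $F$ agrees with a
concave, uniformly elliptic operator, namely the minimum of its tangent planes there.
The estimates of Evans--Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC} bound $u$
in $C^{2,2\eps}$ for some $\eps\in(0,\alpha/2)$. In coordinates, $u(\cdot+y)-u$ then
solves a linear elliptic equation with $C^\eps$ coefficients, whose right-hand side has
$C^\eps$ norm at most $C|y|^{\alpha-\eps}$. The linear Schauder estimate gives
$|D^2u(x+2y)-2D^2u(x+y)+D^2u(x)|\le C|y|^\alpha$, which is the $C^{2,\alpha}$ bound.
\end{proof}

By Lemma~\ref{l:ops}(a), part (i) holds equally for
$\gs_k^{1/k}(t\gl+s\gs_1(\gl)\one)$ with $t>0$, $s\ge0$, and for the other hyperbolic
polynomials in that lemma. Both parts are sharp, by Theorem~\ref{t:sharp}(a) and (b):
the tensor $B$ in those examples is the Schouten tensor of the background, and the
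factor $e^{-2u}$ can be absorbed into $f$.

\vskip 1em
2. \emph{The reflector equation}
\vskip .5em

On the round sphere $S^n\subset\mathbb R^{n+1}$, consider the equation \cite{GWx,Ch}
\begin{equation}\label{e:optic}
\det\Big(g^{-1}\big(\hess u+du\otimes du+\tfrac12(1-|\gra u|^2)g\big)\Big)
=\Big(\frac{1+|\gra u|^2}2\Big)^n\nu(x)\,\phi(T(x,\gra u)),
\end{equation}
where $T(x,p)=-(2p+(1-|p|^2)x)/(1+|p|^2)\in S^n$. The estimates of \cite{Ch} need $C^2$
densities, and either a gradient bound or a constant $\phi$. Under a gradient bound,
Dini densities are treated in \cite{LTW}. No such bound is needed.

\begin{corollary}
Let $u\in C^2(B_r)$ be an admissible solution of (\ref{e:optic}). Suppose that
$\log\nu$ on $B_r$ and $\log\phi$ on $S^n$ have a Dini modulus $\omega$. Then
$\sup_{B_{r/2}}(|\gra u|^2+|\hess u|)\le C(n,r,\omega,\sup\nu,\sup\phi)$.
\end{corollary}

\begin{proof}
The map $T(x,\cdot)$ is an inverse stereographic projection, and
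$|T(x,p)-T(y,q)|\le C\big(\dist(x,y)+\frac{|p-q|}{1+|p|}\big)$. Take $n$th roots and apply
Theorem~\ref{t:grad}(b), then Theorem~\ref{t:hess}(a).
\end{proof}

\section{Proof of Theorem~\ref{t:hess}}\label{s:hess}

The letters $c,C$ denote positive constants with the dependence stated in the theorem.
Shrinking the ball, we may assume $u\in C^2(\overline{B_r})$. Let $x_*$ be its center.

We first remove the constant $K$ from (R). Put $w=e^{K(u-u(x_*))}$. Then
$Kw\,W=\hess w+\tilde A(x,w,\gra w)$ and $F(Kw\,g^{-1}W)=\tilde\psi(x,w,\gra w)$, where
$$\tilde A(x,y,q)=Ky\,\big(A(x,z,p)-Kp\otimes p\big),\qquad
\tilde\psi(x,y,q)=Ky\,\psi(x,z,p),$$
with $z=u(x_*)+K^{-1}\log y$ and $p=q/(Ky)$. The function $w$ lies between two positive
constants. This change of variables preserves the classes $\cC^\alpha$, the Dini
condition and convexity in the gradient, on a fixed neighborhood of the sets we shall
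use. Moreover $\tilde A(\xi,\xi)+\delta|q|^2/(Ky)$ is concave in $q$. Renaming, we may
assume that
\begin{equation}\label{e:R0}
p\mapsto A(x,z,p)(\xi,\xi)+\delta|p|^2\quad\text{is concave for every unit vector }\xi.
\end{equation}

Let $d(x)=r-\dist(x,x_*)$. Let $x_0$ maximize $d^4|\hess u|$, where $|\cdot|$ is the
operator norm, and set $m=|\hess u(x_0)|$. We must bound $d(x_0)^4m$, so we may assume
that it is at least $16$. Then $r_0=m^{-1/4}\le d(x_0)/2$, and
\begin{equation}\label{e:16}
|\hess u|\le16m\quad\text{on }B_{r_0}(x_0).
\end{equation}
It suffices to bound $m$, and we assume from now on that $m$ is large.

A \emph{triple} consists of points $x_i=x(s_i)$, $i=1,2,3$, on a unit speed geodesic
segment $x(s)$ in $B_{r_0}(x_0)$. Let $U(s)=u(x(s))$. Let $P(s)$, $H(s)$ and $e$ be the
components of $\gra u$, $\hess u$ and $\dot x$ in a parallel orthonormal frame, and let
$\Psi(s)=\psi(s,U(s),P(s))$. By (\ref{e:16}), $|P_i-P_2|\le16m\rho_i$ for $i=1,3$. Put
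$$S=\sum_{i=1,3}c_i|P_i-P_2|^2,\qquad
\cE_\alpha=\rho^{\alpha-\kappa-1}\rho'^{\,\kappa-1}.$$
Then $\cE_2=1$ and $\rho_1\rho_3\,\cE_\alpha\le\rho^{\alpha-\kappa}\rho'^{\,\kappa}$. The
Cauchy--Schwarz inequality gives
\begin{equation}\label{e:S}
|P_3-P_1|^2/\rho^2\le S\le Cm^2.
\end{equation}

\begin{lemma}\label{l:taylor}
Consider a triple with $\rho\le C/m$. Let $G(s,z,p)$ be a real function with
$\cC^\alpha$ norm at most $N$, such that $G+\delta'|p|^2$ is concave in $p$ for some
$\delta'\in\mathbb R$. Then
$$[G(s,U,P)]\le CN\big(m+|[P]|+\cE_\alpha\big)-\delta'S.$$
\end{lemma}

\begin{proof}
By concavity there is a vector $v$ with $|v|\le CN$ such that, for $i=1,3$,
$$G(s_2,U_2,P_i)-G(s_2,U_2,P_2)\le v\cdot(P_i-P_2)-\delta'|P_i-P_2|^2.$$
The remaining difference $G(s_i,U_i,P_i)-G(s_2,U_2,P_i)$ is $O(N\rho_i^\alpha)$ if
$\alpha\le1$. If $\alpha>1$, it equals
$$G_s\,(s_i-s_2)+G_z\,(U_i-U_2)+O(N\rho_i^\alpha+Nm\rho_i^2),$$
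with the derivatives taken at $(s_2,U_2,P_2)$. Multiply by $c_i$ and add, using
$[s]=0$, $|[U]|\le8m$ and $\sum_{i=1,3}c_i\rho_i^\alpha\le2\cE_\alpha$.
\end{proof}

The main step is the following. Let $\eps_0=1/(40n)$.

\begin{proposition}\label{p:key}
Let $\beta$ be a weight with $\|\beta\|\le\eps_0$. If $m\ge m_0$, there is a triple of
distinct points with
$$\rho\le C/m,\qquad|[P]|\le Cm^{5/4},\qquad|W(x_2)|\ge cm,$$
such that
\begin{equation}\label{e:key}
\theta\,m\,\beta(\rho)+c\,\cT m^2\rho'\rho\le-\rho_1\rho_3\,[\Psi].
\end{equation}
Here $\theta=\min_iF_i$ and $\cT$ are evaluated at $W(x_2)$. The constants $m_0,c,C$ do
not depend on $\beta$.
\end{proposition}

\begin{proof}
If $A\in\cC^2$, let $\alpha'=2$ and $\beta_A=0$. Otherwise let $\beta_A$ be the weight
given by Lemma~\ref{l:weight} for the exponents $(\tau,\alpha')$, with
$\|\beta_A\|\le\eps_0$ and a large constant $N$ to be fixed in Step 4. For
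$\eta\in(0,\eps_0]$ define
$$\varphi(\rho)=\int_0^\rho(\beta+\beta_A)\,\frac{dt}t+\eta\log\frac\rho{r_0},\qquad
\chi=\frac{64\,\dist(\cdot,x_0)^2}{r_0^2}.$$
Then $\rho^2\varphi'$ is nondecreasing, $\beta+\beta_A\le\rho\varphi'\le3\eps_0$, and
$\varphi\le2\eps_0$ for $\rho\le r_0$. On $B_{r_0}(x_0)$ we have
$|\gra\chi|\le Cm^{1/4}$ and $|\hess\chi|\le Cm^{1/2}$.

\emph{Step 1: the maximum.} Consider
$$\Phi=[U]+m\,\varphi(\rho)-m\,\chi(x(\bar s))$$
on the triples with $s_1\le s_2\le s_3$, $0<\rho\le r_0/2$ and
$\dist(x(\bar s),x_0)\le r_0/2$. Since $|[U]|\le8m$ and $\Phi\to-\infty$ as $\rho\to0$,
the maximum is attained.

Admissibility gives $\Delta u\ge-C$, so $\hess u(x_0)$ has an eigenvalue at least $m/n$.
A short triple in the corresponding direction, with $x(\bar s)=x_0$, has $[U]>m/(3n)$.
Fix this triple, and take $\eta$ so small that $\max\Phi\ge m/(4n)$. At a maximum point
we then have
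$$Q:=[U]\ge\frac m{5n},\qquad\chi(x(\bar s))\le9.$$
The second inequality gives $\dist(x(\bar s),x_0)<r_0/2$. Since $Q\le2L/\rho$, the first
gives $\rho\le C/m<r_0/2$.

The three points are distinct. Indeed, if $s_1=s_2$, replace them by $s_1-t$ and
$s_2+t$. Then $\bar s$ is unchanged, $[U]$ changes by $o(t)$ by symmetry, and $\varphi$
increases by $\varphi't+o(t)$. This contradicts maximality. The case $s_2=s_3$ is the
same. So the maximum is interior. Shift the parameter so that $s_2=0$.

\emph{Step 2: variations along the geodesic.} Since $\cD\Phi\le0$,
Lemma~\ref{l:dyson} gives
\begin{equation}\label{e:along}
[H](e,e)=[U'']\le-\frac{2m(\beta+\beta_A)(\rho)}{\rho_1\rho_3}+Cm^{3/2}.
\end{equation}

Let $\Pi$ be the quadratic polynomial that interpolates $U$ at the maximizing points,
and let $E=U-\Pi$. Then $[\Pi]=Q$ for every choice of points, and $E(s_i)=0$. Hence
$\de_i[U]=c_iE'(s_i)$ at the maximum. For $i=1,3$, the equation $\de_i\Phi=0$ gives
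$|E'(s_i)|\le\rho_i\rho\,m\,(\varphi'+Cm^{1/4})$. As $\Pi'(s_3)-\Pi'(s_1)=2Q\rho$, we obtain
$$U'(s_3)-U'(s_1)\ge m\rho\Big(\frac2{5n}-3\eps_0-Cm^{-3/4}\Big)\ge\frac{m\rho}{5n}.$$
By (\ref{e:S}),
\begin{equation}\label{e:Slow}
S\ge m^2/(25n^2).
\end{equation}

For the middle point, $\de_2\Phi=0$ and $\de_2^2\Phi\le0$ give
$$|c_2E'(s_2)|\le Cm^{5/4},\qquad c_2E''(s_2)+2(\de_2c_2)E'(s_2)\le Cm^{3/2}.$$
Since $|\de_2c_2|\le|c_2|/\rho'$, it follows that
$-E''(s_2)\le C(m^{3/2}\rho^2+m^{5/4}\rho)\le Cm^{1/4}$. Thus
$U''(s_2)\ge2Q-Cm^{1/4}$, and $|W(x_2)|\ge cm$.

\emph{Step 3: variations of the geodesic.} Fix a unit vector $\xi$ at $x_2$. Transport
$e$ parallelly along $t\mapsto\exp_{x_2}(t\xi)$, and let $x_t(s)$ be the geodesics with
these initial points and velocities. Keep the $s_i$ fixed. At $t=0$ put
$J=\de_tx_t$ and $Z=\gra_t\de_tx_t$.

The Jacobi field $J$ has $J(0)=\xi$ and $J'(0)=0$. Also $Z(0)=0$. Differentiating the
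Jacobi equation in $t$ bounds $Z'(0)$ and $Z''$ in terms of $|Rm|$ and $|\gra Rm|$.
In the parallel frame, therefore,
$$J(s)=\xi+O(s^2),\qquad Z(s)=sZ'(0)+O(s^2),\qquad|Z'(0)|\le C.$$
By (\ref{e:16}), $P\cdot Z=s\,P(0)\cdot Z'(0)+O(ms^2)$. The bracket annihilates linear
functions, and the bracket of a term $O(s^2)$ is $O(1)$. Hence
$$\de_t[U]=[P\cdot J]=[P]\cdot\xi+O(1),\qquad
\de_t^2[U]=[H(J,J)+P\cdot Z]=[H](\xi,\xi)+O(m).$$
The conditions $\de_t\Phi=0$ and $\de_t^2\Phi\le0$, for all $\xi$, now give
\begin{equation}\label{e:across}
|[P]|\le Cm^{5/4},\qquad[H]\le Cm^{3/2}I.
\end{equation}

\emph{Step 4: the equation.} Freeze $F^{ij}$ at $W(x_2)$. By concavity, the function
$F^{ij}W_{ij}(x(s))-\Psi(s)$ has its minimum at $s_2$. As $c_1,c_3>0$,
$$[\Psi]\le F^{ij}[H_{ij}]+[F^{ij}A_{ij}].$$
The matrix $F^{ij}-\theta e^ie^j$ is nonnegative. So (\ref{e:along}) and
(\ref{e:across}) give
$$F^{ij}[H_{ij}]\le-\frac{2\theta m(\beta+\beta_A)(\rho)}{\rho_1\rho_3}+C\cT m^{3/2}.$$
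By (\ref{e:R0}), Lemma~\ref{l:taylor} applies to $G=F^{ij}A_{ij}$, with norm at most
$C\cT$ and $\delta'=\delta\cT$. Together with (\ref{e:Slow}) and (\ref{e:across}), it gives
$$[F^{ij}A_{ij}]\le\cT\big(Cm^{5/4}+C\cE_{\alpha'}-cm^2\big).$$
For large $m$ we conclude that
$$2\theta m(\beta+\beta_A)(\rho)+c\,\cT m^2\rho'\rho
\le-\rho_1\rho_3[\Psi]+C\cT\rho_1\rho_3\,\cE_{\alpha'},$$
where $c$ and $C$ do not depend on $N$. If $\alpha'=2$, the last term is absorbed by
the second term on the left. If $\alpha'<2$, then (E$'_\tau$), $\psi\ge c$ and
$|W|\le Cm$ give $\theta m\ge c\,\cT m^{-\tau}$. By the choice of $\beta_A$, the last term
is then at most
$$\frac CN\,\cT\big(m^{-\tau}\beta_A(\rho)+m^2\rho'\rho\big)
\le\frac{C}N\big(\theta m\beta_A(\rho)+\cT m^2\rho'\rho\big).$$
This is absorbed once $N$ is fixed large enough, and (\ref{e:key}) follows.
\end{proof}

It remains to choose $\beta$ in each case.

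\vskip .5em
\underline{case (a)}: Put $t=m\rho$ and $t'=m\rho'$, so that $t'\le t\le C$. For $i=1,3$,
$$\Psi_2-\Psi_i\le\Psi_2\,|\log\Psi_2-\log\Psi_i|\le C\Psi_2\,\omega(m\rho_i).$$
Since $\omega(t)/t$ is nonincreasing,
$$-\rho_1\rho_3[\Psi]=\frac{\rho_3}\rho(\Psi_2-\Psi_1)+\frac{\rho_1}\rho(\Psi_2-\Psi_3)
\le C\Psi_2\,\omega(t').$$
Let $X=\theta m/\Psi_2$. Dividing (\ref{e:key}) by $\Psi_2\le C$, and using (E$_0$), we get
\begin{equation}\label{e:dini}
X\beta(\rho)+\cT\,t't\le C_1\,\omega(t'),\qquad X\ge c_0,
\end{equation}
with $c_0,C_1$ independent of $\beta$. Choose
$$\beta(\rho)=\frac{3C_1}{c_0}\,\omega(\zeta(m\rho)),\qquad
\zeta(t)=\frac{\eps^2t}{\eps^2+t^2}.$$
The function $t\,\omega(\zeta(t))$ is nondecreasing. For $t\le\eps$ this is clear. For
$t\ge\eps$ it is the product of $t\zeta$ and $\omega(\zeta)/\zeta$, which are both
nondecreasing. Moreover $\zeta\le\min(t,\eps^2/t)$, so that
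$$\|\beta\|\le\frac{6C_1}{c_0}\int_0^\eps\omega(t)\,\frac{dt}t.$$
By the Dini condition we can fix $\eps$, independently of $m$, with
$\|\beta\|\le\eps_0$.

Now (\ref{e:dini}) gives $3\omega(\zeta(t))\le\omega(t')$, and hence $t'>2\zeta(t)$. Since
$t'\le t$, this forces $t>\eps$, and then $t't>2t\zeta(t)>\eps^2$. As $\eps<t\le C$, we also
have $\beta(\rho)\ge c$. Returning to (\ref{e:dini}), we find $X+\cT\le C$. On the other
hand, Lemma~\ref{l:grow} with $R=Cm/\Psi_2\ge cm$ gives $X+\cT\ge cm^{\gamma_0}$. So $m$ is
bounded.

\vskip .5em
\underline{case (b)}: We may assume $\alpha<2$. Lemma~\ref{l:taylor} with $G=-\psi$ and
$\delta'=0$ gives $-[\Psi]\le C(m^{5/4}+\cE_\alpha)$. By (E$_\gamma$) and $\psi\ge c$, we
have $\theta m\ge cm^{-\gamma}$. Since $\cT\ge1$, for large $m$ the inequality
(\ref{e:key}) becomes
$$m^{-\gamma}\beta(\rho)+m^2\rho'\rho\le C_2\,\rho^{\alpha-\kappa}\rho'^{\,\kappa},$$
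with $C_2$ independent of $\beta$. For large $m$, the weight of Lemma~\ref{l:weight}
with $N=C_2$ and $\eps=\eps_0$ contradicts this.

\vskip .5em
\underline{case (c)}: Take any weight with $\|\beta\|\le\eps_0$. Then (\ref{e:key}) gives
$c\,\cT m^2\le-[\Psi]$. If $\psi$ is convex in $p$, Lemma~\ref{l:taylor} gives
$-[\Psi]\le Cm^{5/4}$, so $m$ is bounded. In general it applies with $\delta'=-C$ and
gives $-[\Psi]\le Cm^2$, so that $\cT\le C$. Condition (A), together with
$|W(x_2)|\ge cm$ and $\psi\le C$, then bounds $m$. \qed

\section{Proof of Theorem~\ref{t:grad}}\label{s:grad}

We again assume $u\in C^2(\overline{B_r})$, and let $d$ be as before. Let $x_0$ maximize
$d\,|\gra u|$, and put $L=|\gra u(x_0)|$. We show that $R=L\,d(x_0)/2$ cannot be large.
Note that $L\ge2R$.

Replace $g$ by $L^2g$. In the new metric, $|\gra u(x_0)|=1$ and $|\gra u|\le2$ on
$B_R(x_0)$. The tensor $W$ is unchanged, while its eigenvalues are divided by $L^2$.
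Let $\Psi=F(g^{-1}W)$ in the new metric. On any ball of fixed radius about $x_0$, the
curvature, the tensor $B$ and the oscillations of $a$ and $b$ tend to zero as
$R\to\infty$. The injectivity radius tends to infinity. From now on $a,b,\gl^*$ denote
the values at $x_0$.

Let $\eps_1=\delta_2/(100\sqrt n)$. Choose $t_1<t_2$ and a function
$\varphi\in C^1[0,\infty)\cap C^2(0,\infty)$, with $\varphi(0)=0$ and
$\frac14\le\varphi'\le3$, such that
$$\varphi'(t)=\frac14+\frac1{2(1+t^{1/4})}\ \text{ on }[0,t_1],\qquad
|\varphi''|,\ \frac{\varphi'}t\le\eps_1\ \text{ on }[t_1,\infty),\qquad
\varphi(t_2)\ge2t_2.$$
This is possible: take $t_1$ large, and let $\varphi'$ rise slowly to $3$ after $t_1$.
For a small $\eps>0$ consider
$$\Phi(x,y)=u(x)-u(y)-\varphi(\dist(x,y))-\eps\,\dist(x,x_0)^2$$
on the set where $\dist(x,y)\le t_2$ and $\eps\,\dist(x,x_0)^2\le2t_2$. Below, $o(1)$
denotes a quantity that can be made as small as we wish by taking first $\eps$ small
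and then $R$ large.

On the boundary of this set and on the diagonal, $\Phi\le0$. Since
$\varphi'(0)<1=|\gra u(x_0)|$, the maximum of $\Phi$ is positive. So it is attained at an
interior pair $(x,y)$ with $t=\dist(x,y)>0$. Use a parallel frame along the geodesic
from $y$ to $x$, and let $e$ be its direction. The first order conditions give
$\gra u(y)=\varphi'(t)e$ and $\gra u(x)=\varphi'(t)e+o(1)$. With $X=\hess u(x)$ and
$Y=\hess u(y)$, it follows that
$$W(x)=X+A_*+o(1),\qquad W(y)=Y+A_*+o(1),\qquad
A_*=\varphi'^2\,(a\,e\otimes e+bI).$$
The eigenvalues of $A_*$ are $\varphi'^2\gl^*$. In case (a), $\Psi=o(1)$. In case (b),
$\Psi=(L^{-2}+|\gra u|^2)h$. So in both cases
\begin{equation}\label{e:Psi}
\Psi(y)\le5\Lambda,\qquad\Psi(x)-\Psi(y)=o(1).
\end{equation}

Move $x$ and $y$ along geodesics with velocities $\xi$ and $\xi'$, and vary the joining
geodesic by the field that interpolates linearly between them. The second variation
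formula for length gives
\begin{equation}\label{e:two}
X(\xi,\xi)-Y(\xi',\xi')\le\varphi''\langle\xi-\xi',e\rangle^2
+\frac{\varphi'}t\,|(\xi-\xi')^\perp|^2+o(1)\,(|\xi|^2+|\xi'|^2).
\end{equation}
Let $O=I-2e\otimes e$ be the reflection, so that $OA_*O=A_*$. Let $T=-\varphi''(t)$. We
rule out three ranges of $t$.

\emph{Small distances, $t\le t_0$.} Here $t_0<\min(1,t_1)$ is a small constant, so that
$T\ge t^{-3/4}/32$. Taking $\xi'=0$ in (\ref{e:two}) gives $W(x)\le\frac4tI$ and
$W(x)(e,e)\le-T/2$, if $t_0$ is small. Taking $\xi'=O\xi$ gives
$$OW(y)O\ge W(x)+4T\,e\otimes e-I.$$
By Lemma~\ref{l:neg} and (\ref{e:mono}), $\Psi(y)\ge cT^3t^2-1\ge ct^{-1/4}-1$. We fix
$t_0$ so small that this contradicts (\ref{e:Psi}).

\emph{Intermediate distances, $t_0\le t\le t_1$.} Here $T\ge T_0$ for a constant $T_0>0$.
We combine the reflection with a contraction. Take $\xi'=(1-\eta)O\xi$ in
(\ref{e:two}), where $0<\eta<1$. This gives
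$$W(x)\le(1-\eta)^2\,OW(y)O+(2\eta-\eta^2)A_*-T_0\,e\otimes e
+\Big(\frac{3\eta^2}{t_0}+o(1)\Big)I.$$
Since $b\le-\delta_1$,
$$(2\eta-\eta^2)A_*\le18\eta\Lambda\,e\otimes e-\frac{\eta\delta_1}{16}I.$$
Fix $\eta$ with $18\eta\Lambda\le T_0$ and $3\eta/t_0\le\delta_1/32$. Then (\ref{e:mono})
gives
$$\Psi(x)+\frac{\eta\delta_1}{32}-o(1)\le(1-\eta)^2\Psi(y)\le\Psi(y),$$
which contradicts (\ref{e:Psi}).

\emph{Large distances, $t\ge t_1$.} Taking $\xi'=0$, and then $\xi=0$, in (\ref{e:two}) gives
$$W(x)\le A_*+2\eps_1I,\qquad W(y)\ge A_*-2\eps_1I.$$
Recall that $\varphi'^2\ge\frac1{16}$. The first inequality implies
$\gl^*+32\eps_1\one\in\Gamma$, which is impossible if
$\dist(\gl^*,\Gamma)\ge\delta_2$. The only other possibility is that we are in case (a),
with $\gl^*\in\Gamma$ and $\dist(\gl^*,\de\Gamma)\ge\delta_2$. Then
$A_*-3\eps_1I\in\Gamma$, and the second inequality gives $\Psi(y)\ge\eps_1$. This
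contradicts $\Psi=o(1)$.

Hence $R$ is bounded, and the theorem follows. \qed

\section{Proof of Theorem~\ref{t:sharp}}\label{s:sharp}

Write $A_0(p)=p\otimes p-\frac12|p|^2g$.

\vskip .5em
\underline{case (a)}: We work in $B_{1/2}\subset\mathbb R^n$, and let the Hessian drift
slowly along a level set of $F$. For $s\ge0$ let
$$D(s)=\frac{\operatorname{diag}(1+s,1,\dots,1)}{F(1+s,1,\dots,1)}.$$
Then $F(D(s))=1$ and $D(0)=I$. Since $k\ge2$, $|D(s)|\to\infty$ as $s\to\infty$. Fix $T>0$
and a smooth function $\Theta:\mathbb R\to[0,T]$ that equals $0$ on $(-\infty,0]$ and $T$ on
$[1,\infty)$. For small $\eps$ and $r_1$, and with $t=|x|$, define
$$u(x)=\tfrac12\langle D(\vartheta(t))x,x\rangle,\qquad
\vartheta(t)=\Theta\Big(\eps\int_t^{r_1}\omega(s)\,\frac{ds}s\Big).$$
The integral diverges at $0$, so $\vartheta=T$ near the origin. Thus $u$ is smooth and
$D^2u(0)=D(T)$.

For $j=1,2,3$ we have $t^j|\vartheta^{(j)}|\le C_T\,\eps\,\omega(t)$. Hence on $B_{r_1}$
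$$|W-D(\vartheta(t))|+t\,|\gra W|\le C_T\big(\eps\,\omega(t)+t^2\big),$$
with $C_T$ independent of $\eps$ and $r_1$. Recall that $\omega(t)\ge\omega(1)t$ for
$t\le1$. Choose $\eps$ and $r_1$ so small that, on $B_{r_1}$, we have $W>0$,
$|\gra u|\le1$, and $f=F(W)$ satisfies $\frac12\le f\le2$ and
\begin{equation}\label{e:fmod}
|f-1|+t\,|\gra f|\le C\omega(t)
\end{equation}
with $C=1$. Outside $B_{r_1}$ we have $u=|x|^2/2$ and $W=I+A_0(x)>0$. So (\ref{e:fmod})
holds on all of $B_{1/2}$, with $C$ independent of $T$.

Let $|x|\ge|y|$. If $|x-y|\ge|x|/2$, use the bound on $f-1$ in (\ref{e:fmod}). Otherwise
use the bound on $\gra f$. Either way $|f(x)-f(y)|\le C\omega(|x-y|)$. Now let
$T\to\infty$.

\vskip .5em
\underline{case (b)}: This is a one-dimensional example of Heinz--Lewy type; compare
\cite{STW}. Take $M=\mathbb R\times S^{n-1}$ with coordinate $t$ on $\mathbb R$, and let
$B=\frac12g-dt\otimes dt$. For $n\ge3$ this is the Schouten tensor of $M$. Let $u=u(t)$,
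$v=u'$ and $\mu=\frac12(1-v^2)$. The eigenvalues of $W$ are $(v'-\mu,\mu,\dots,\mu)$.

For $0<\eps\le\frac12$ put $N=(v^2+\eps^2)^{1/2}$, and solve
$$v'=\mu+N^{-2/\gamma},\qquad u(0)=v(0)=0.$$
As long as $|v|\le\frac12$, we have $N^{-2/\gamma}\le v'\le2N^{-2/\gamma}$. So the solution
exists, with $|v|\le\frac12$, for
$|t|\le r=\frac12\int_0^{1/2}s^{2/\gamma}ds$. On this interval $W>0$ and
$|t|\le N^{1+2/\gamma}$. Also $u''(0)\ge\eps^{-2/\gamma}$, which is unbounded.

The first eigenvalue of $W$ is $N^{-2/\gamma}$. Hence
$H_\gamma(W)=\big(\frac1n(N^2+(n-1)\mu^{-\gamma})\big)^{-1/\gamma}$. When $\gamma=1$ and
$l\ge1$,
$$\frac{\gs_k}{\gs_l}(W)=\mu^{k-l}\,
\frac{\binom{n-1}{k-1}+\binom{n-1}k\mu N^2}{\binom{n-1}{l-1}+\binom{n-1}l\mu N^2}.$$
In both cases $F(W)=h_\eps(v^2)$, where $h_\eps$ is bounded in $C^\infty[0,\frac14]$ and
bounded below by a positive constant, uniformly in $\eps$. This proves the second
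assertion.

For the first, it remains to bound $v^2$ in $\cC^\alpha$ as a function of $t$, where
$\alpha=2\gamma/(2+\gamma)$. The equation for $v$ gives $|(v^2)'|\le CN^{1-2/\gamma}$ and
$|(v^2)''|\le CN^{-4/\gamma}$. Since $N\ge|t|^{\alpha/2}$, we obtain
$|(v^2)'|\le C|t|^{\alpha-1}$ if $\gamma\le2$, and $|(v^2)''|\le C|t|^{\alpha-2}$ if
$\gamma>2$. Integration gives the bound.

\vskip .5em
\underline{case (c)}: In a small ball of $\mathbb R^n$, let $x'=(x_1,\dots,x_{k-1})$ and
$$N=(|x'|^2+\eps^2)^{1/2},\qquad\nu=\frac\tau{2+\tau},\qquad u=N^{1+\nu}.$$
The Hessian of $u$ in $x'$ is
$H=(1+\nu)N^{\nu-1}\big(I-(1-\nu)\,x'\otimes x'/N^2\big)$. It is positive definite, and
$H(0)$ is unbounded as $\eps\to0$. For $0\le j\le k-1$, $\gs_j(H)$ is a smooth positive
function of $(x',\eps)\ne0$, homogeneous of degree $j(\nu-1)$. With $\gs_{-1}=0$, define
$$\mu=\frac{\gs_l(H)}{\gs_{k-1}(H)-\gs_{l-1}(H)},\qquad
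B=\mu\,dx_k\otimes dx_k-A_0(\gra u).$$
For small $N$ we have $\mu>0$. Then $W=\operatorname{diag}(H,\mu,0,\dots,0)$ lies in
$\Gamma_k^+$, and
$$\gs_k(W)=\mu\,\gs_{k-1}(H)=\gs_l(H)+\mu\,\gs_{l-1}(H)=\gs_l(W).$$
So $F(W)$ is a constant.

It remains to estimate $B$. The tensor $A_0(\gra u)$ is homogeneous of degree $2\nu$ in
$(x',\eps)$. If $k-l\ge2$, then
$\mu=(\gs_l/\gs_{k-1})\,(1-\gs_{l-1}/\gs_{k-1})^{-1}$. Here the first factor has degree
$(1-\nu)\tau=2\nu$, and $\gs_{l-1}/\gs_{k-1}$ vanishes or has positive degree. If
$k-l=1$, then $\mu=(1-\gs_{l-1}/\gs_l)^{-1}$, and $\gs_{l-1}/\gs_l$ has degree
$1-\nu=2\nu$. In all cases $B$ is bounded, and $|D^jB|\le CN^{2\nu-j}$ for $j=1,2$. Since
$N\ge|x'|$, integration along segments bounds $B$ in $\cC^{2\nu}$, uniformly in $\eps$.
Finally, $2\nu=2\tau/(2+\tau)$. \qed

\end{document}
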